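\documentclass[12pt, reqno, a4paper]{amsart}
\usepackage{amssymb, amsmath, amsthm, enumitem}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Mod}[1]{\ (\mathrm{mod}\ #1)}
\renewcommand{\leq}{\leqslant}
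\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Multiplicative recurrence of quadratic polynomials]{Multiplicative recurrence of irreducible quadratic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which irreducible quadratic polynomials have a multiplicatively recurrent set of values: the only obstructions are $p$-adic. The proof rests on a new cancellation theorem. Every non-pretentious multiplicative function has small mean along almost all quadratic polynomials of a fixed discriminant, over arbitrarily short ranges, with ordinary averages and at every scale.
\end{abstract}

\maketitle

\section{Introduction}

The values of an integer polynomial form a set of additive recurrence exactly when the polynomial has a root modulo every positive integer. This criterion of Kamae and Mend\`es France \cite{KMF} completes the theorem of Furstenberg and S\'ark\"ozy on square differences. We study its multiplicative counterpart.

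\begin{definition}[Multiplicative recurrence]
We say that $R\subseteq\Q_{>0}\setminus\{1\}$ is a \textit{set of multiplicative recurrence} if the following holds. Whenever $(T_n)_{n\in\N}$ is a measure-preserving action of $(\N,\times)$ on a probability space $(\mathcal X,\mathcal B,\mu)$ and $\mu(E)>0$, some $m/n\in R$ satisfies $\mu(T_m^{-1}E\cap T_n^{-1}E)>0$.
\end{definition}

\begin{definition}[Topological multiplicative recurrence]
We say that $R$ is a \textit{set of topological multiplicative recurrence} if every finite coloring of $\N$ has two integers $m,n$ of the same color with $m/n\in R$.
\end{definition}

The first property implies the second \cite[Proposition 2.13]{DLMS}. For families with two parameters, the work of Frantzikinakis and Host \cite{FH} and of Frantzikinakis, Klurman, and Moreira \cite{FKM} reaches binary quadratic forms. For one parameter, the theory is complete in degree one. Donoso, Le, Moreira, and Sun \cite[Theorem 1.10]{DLMS} showed that $a\N+b$ is multiplicatively recurrent if and only if $a\mid b(b-1)$. Following \cite{DLMS, CMT}, Leung and T\'afula \cite{LT} settled all M\"obius transformations by constructing large cliques. Leung \cite{Leu} has since treated $\lfloor n^c\rfloor$ for $1<c<6/5$.

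In this paper, we pass to degree two. For $P\in\Z[x]$, put
\[
R_P:=\{P(n)\,:\,n\in\N,\ P(n)>1\}.
\]
If $P$ is an irreducible quadratic, then $R_P$ contains no infinite semigroup \cite[Theorem 1.9]{DLMS}, so the reason for recurrence in the linear case disappears. The analytic approach of \cite{FKM} would require cancellation of multiplicative functions along $P(n)$, which for the Liouville function is an open conjecture of Chowla. We have found no irreducible quadratic in the literature for which recurrence is known. Our main result decides the question for all of them.

\begin{theorem}\label{thm:main}
Let $P\in\Z[x]$ be a quadratic polynomial, irreducible over $\Q$, with positive leading coefficient. The following are equivalent:
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $R_P$ is a set of multiplicative recurrence.
\item $R_P$ is a set of topological multiplicative recurrence.
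\item For every prime $p$, the polynomial $P$ takes the value $0$ or $1$ on $\Z_p$.
\end{enumerate}
\end{theorem}

Condition (iii) says that $P(P-1)$ has a root modulo every positive integer. For instance, an irreducible polynomial $n^2+c$ is recurrent if and only if $1-c$ is a square. The polynomial
\[
6n^2+5n+2=1+(2n+1)(3n+1)
\]
is also recurrent, although it is never $0$ or $1$ at an integer.

We obtain many large intersections, at every scale.

\begin{theorem}\label{thm:count}
Let $P$ be as in Theorem \ref{thm:main} and suppose that \textnormal{(iii)} holds. For every measure-preserving action of $(\N,\times)$, every measurable set $E$ and every $\eps>0$, we have
\[
\big|\{n\leq x\,:\,P(n)>1,\ \mu(E\cap T_{P(n)}^{-1}E)>\mu(E)^2-\eps\}\big|\geq\frac{x}{(\log x)^{\log4-1+o(1)}}
\]
as $x\to\infty$. Here $\log 4-1=0.386\ldots$
\end{theorem}

\begin{corollary}\label{cor:dio}
Let $P$ be as in Theorem \ref{thm:main}. Then \textnormal{(iii)} holds if and only if
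\[
\liminf_{n\to\infty}\max_{1\leq j\leq r}|f_j(P(n))-1|=0
\]
for every $r\in\N$ and all completely multiplicative $f_1,\ldots,f_r:\N\to\mathbb S^1$.
\end{corollary}

The main work lies in finding an unconditional substitute for Chowla's conjecture. Given a non-square integer $D\equiv0,1\Mod4$, let
\[
\mathcal Q_D(X):=\{As^2+Bs+C\in\Z[s]\,:\,B^2-4AC=D,\ 1\leq A\leq X,\ 0\leq B<2A\}.
\]
This set has $\asymp_D X$ elements. We call a completely multiplicative $f:\N\to\mathbb S^1$ \textit{$D$-pretentious} if, for some Dirichlet character $\chi$ and some $\tau\in\R$,
\begin{equation}\label{eq:pret}
\sum_{p\text{ split in }\Q(\sqrt D)}\frac{1-\operatorname{Re}f(p)\overline{\chi}(p)p^{-i\tau}}{p}<\infty.
\end{equation}

\begin{theorem}\label{thm:lines}
If a completely multiplicative $f:\N\to\mathbb S^1$ is not $D$-pretentious, then
\[
\lim_{H\to\infty}\limsup_{X\to\infty}\frac1X\sum_{G\in\mathcal Q_D(X)}\bigg|\frac1H\sum_{s=1}^Hf(|G(s)|)\bigg|^2=0.
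\]
\end{theorem}

Ter\"av\"ainen \cite{Ter} and Grimmelt, Merikoski, Pandey, and Pascadi \cite{GMPP} obtained cancellation on average over families of polynomials in which the discriminant varies. In Theorem \ref{thm:lines} it is fixed, and so the theorem gives information about each individual polynomial. Indeed, if $d\mid P(\nu)$, then $P(\nu+sd)/d$ has the same discriminant as $P$. Here is one consequence, which needs no local condition.

\begin{corollary}\label{cor:omega}
Let $P$ be as in Theorem \ref{thm:main} and let $k\in\N$. Each residue class modulo $k$ contains $\Omega(|P(n)|)$ for at least $x/(\log x)^{\log4-1+o(1)}$ integers $n\leq x$.
\end{corollary}

We outline the proof of Theorem \ref{thm:lines}. Expanding the square leads to pairs $\xi,\xi'$ in a lattice of $\Q(\sqrt D)$ with
\[
\det(\xi',\xi)=t,\qquad \xi'\equiv\xi\Mod t,\qquad |t|\ll H.
\]
Without the congruence, these would be the pairs lying in a common narrow sector, and the method of Matom\"aki and Radziwi\l\l\ \cite{MR} would apply. The new step is to remove the congruence by means of the symmetry
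\[
(\xi,\xi')\longmapsto(\gamma\xi,\xi'/\overline\gamma),
\]
which exchanges small prime factors between $\xi$ and $\overline{\xi'}$. It preserves $t$ and multiplies the summand by a constant, but it multiplies the ratio $\xi'/\xi\bmod t$ by $(\Nm\gamma)^{-1}$. One can take $\gamma$ close to $1$, so the scale does not change. This is why we need neither the logarithmic averaging of Tao's entropy decrement argument \cite{Tao} nor the recent work \cite{OAI} on ordinary two-point correlations.

The method only detects those $n$ for which $P(n)$ has a divisor close to $n$. In contrast to \cite{LT}, we therefore do not obtain a set of return times of positive density.

\medskip
\noindent\textit{Notation.}
We write $\mathcal M$ for the compact group of completely multiplicative functions $\N\to\mathbb S^1$, which we extend to $\Q_{>0}$. We put $K:=\Q(\sqrt D)$ and $K_\R:=K\otimes\R$. The ring of integers is $\OO$, the norm is $\Nm$, and a bar on an element or an ideal of $K$ is Galois conjugation. For $\gamma\in K^\times$, we write $\gamma\equiv^+1\Mod q$ if $\gamma$ is positive at all real places and $v_\fp(\gamma-1)\geq v_\fp(q)$ for all $\fp\mid q$. The \textit{angle} of $\alpha\in K_\R^\times$ is $\vartheta(\alpha):=\arg\alpha$ if $D<0$, and $\vartheta(\alpha):=\frac12\log|\alpha/\overline\alpha|$ if $D>0$. Implied constants may depend on all fixed data, such as fields, moduli and test functions.

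\section{Proof of Theorem \ref{thm:main}: $\textnormal{(ii)}\implies\textnormal{(iii)}$}\label{sec:nec}

This direction uses $p$-adic colorings of the kind found in \cite{DLMS, LT}. Suppose that $P$ omits both $0$ and $1$ on $\Z_p$. By compactness, there is $k\in\N$ such that $v_p(P(n))<k$ and $v_p(P(n)-1)<k$ for all $n$. Consider the homomorphism
\[
c:\Q_{>0}\to\Z/k\Z\times(\Z/p^k\Z)^\times,\qquad c(x):=\big(v_p(x),\ xp^{-v_p(x)}\big).
\]
If $c(P(n))$ were the identity, then $v_p(P(n))=0$ and $P(n)\equiv1\Mod{p^k}$, which is impossible. Hence no two integers of the same color under $c$ have their ratio in $R_P$, and (ii) fails.

\section{Proof of Theorem \ref{thm:lines}: Narrow sectors}\label{sec:sectors}

In this section and the next, $f\in\mathcal M$ is fixed and is not $D$-pretentious. Let $Q$ be an integral binary quadratic form of discriminant $D$, and put $a_Q:=Q(1,0)$. We identify $\Z^2$ with a lattice $\Lambda\subseteq\OO$ in such a way that $Q(\xi)=\Nm\xi/a_Q$. Determinants and Euclidean lengths are those of $\Z^2$. Thus $\det(\xi',\xi)$ is a constant multiple of $\xi\overline{\xi'}-\overline\xi\xi'$. Let $\Lambda'$ be the set of primitive vectors of $\Lambda$, and put
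\[
F(\xi):=f(|Q(\xi)|).
\]
Our aim in this section is the following estimate.

\begin{proposition}\label{prop:sector}
For every periodic $\beta:\Lambda^2\to\mathbb C$ and every $\Psi\in C_c(K_\R^\times\times K_\R^\times\times\R)$,
\[
\lim_{H\to\infty}\limsup_{M\to\infty}\frac1{HM^2}\bigg|\sum_{\xi,\xi'\in\Lambda'}F(\xi)\overline{F(\xi')}\beta(\xi,\xi')\Psi\Big(\frac\xi M,\frac{\xi'}M,\frac{\det(\xi',\xi)}H\Big)\bigg|=0.
\]
\end{proposition}

We follow the iteration of Matom\"aki and Radziwi\l\l\ \cite{MR}, which J\"arviniemi and Ter\"av\"ainen \cite{JT} adapted to Gaussian almost primes in sectors.

Let $q\in\N$ be divisible by the discriminant of $K$. Let $\Xi_q$ be the group of Hecke characters $\chi$ of the ideals coprime to $q$ such that, for some real \textit{frequency} $k=k(\chi)$,
\[
\chi((\gamma))=e^{ik\vartheta(\gamma)}\qquad\text{whenever }\gamma\equiv^+1\Mod q.
\]
The dual group $\mathcal G_q$ is a finite union of circles, one for each narrow ray class. An ideal $\fa$ defines a point $[\fa]\in\mathcal G_q$. For $\gamma\equiv^+1\Mod q$, the point $[(\gamma)]$ lies on the identity circle and has coordinate $\vartheta(\gamma)$, taken modulo the angles of the units $\equiv^+1\Mod q$. We use three known results.
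\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} For fixed $B\geq 1$ and non-trivial $\chi\in\Xi_q$ with $|k(\chi)|\leq Y^B$, we have $\sum_{\Nm\fp\leq Y}\chi(\fp)\ll_B Y(\log Y)^{-B}$. This follows from Coleman's zero-free region \cite{Col}.
\item\label{H2} There is $c_0\in(0,1/8)$ such that, for $w\in C_c^\infty([0,\infty))$ and non-trivial $\chi\in\Xi_q$, we have $\sum_\fa\chi(\fa)w(\Nm\fa/Y)\ll Y^{1/2}(1+|k(\chi)|)^{1/2-c_0}$. This follows from subconvexity \cite[Theorem 1.1]{MV} by Mellin inversion.
\item\label{H3} A $1$-bounded completely multiplicative function $g$ on ideals has mean value zero, unless $\sum_\fp(1-\operatorname{Re}g(\fp)\Nm\fp^{-i\tau})/\Nm\fp<\infty$ for some $\tau\in\R$. This is Hal\'asz's theorem for ideals; see \cite{DMV}.
\end{enumerate}

Let $\A$ be the set of integral ideals which are coprime to $q$ and not divisible by a rational prime. Call a fractional ideal \textit{rational} if it has a generator in $\Q$.

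\begin{lemma}\label{lem:sieve}
Let $c(\fa)$ be supported on integral ideals coprime to $q$ of norm at most $Y$, where $Y\geq1$. Then
\[
\sum_{|k(\chi)|\leq U}\Big|\sum_\fa c(\fa)\chi(\fa)\Big|^2\ll(U+Y)\sum_{\fa/\fb\text{ rational}}|c(\fa)c(\fb)|.
\]
\end{lemma}

\begin{proof}
Suppose that $[\fa]$ and $[\fb]$ are at a small distance $\delta\geq0$. Then $\fa\overline\fb$ has a totally positive generator $\alpha\in\OO$ with $|\vartheta(\alpha)|=\delta$, so that $|\alpha-\overline\alpha|\ll Y\delta$. Hence either $\delta\gg1/Y$ or $\fa/\fb$ is rational. The rational ideals have finite image in $\mathcal G_q$. It follows that the distinct points $[\fa]$ are $\gg1/Y$ apart, and that $[\fa]=[\fb]$ only if $\fa/\fb$ is rational. Now apply the large sieve on each circle.
\end{proof}

\begin{lemma}\label{lem:moments}
Let $Y\geq2$, $Z\geq1$ and $\ell\in\N$. For $1$-bounded coefficients $a_\fp,b_\fb$, we have
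\[
\sum_{|k(\chi)|\leq Y^\ell Z}\bigg|\frac1Y\sum_{\substack{\fp\in\A\\Y<\Nm\fp\leq2Y}}a_\fp\chi(\fp)\bigg|^{2\ell}\bigg|\frac1Z\sum_{\substack{\fb\in\A\\\Nm\fb\leq Z}}b_\fb\chi(\fb)\bigg|^2\leq(C\ell)^{2\ell},
\]
where $C$ depends only on $K$ and $q$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:sieve}, it suffices to show that at most $O(\ell)^{2\ell}Y^\ell Z$ tuples make $\fp_1\cdots\fp_{2\ell}\fb\overline{\fb'}$ rational. Suppose that $u$ conjugate pairs can be removed from $\fp_1,\ldots,\fp_{2\ell}$ so as to leave a product $\mathfrak m\in\A$. There are at most $(2\ell)^{2u}O(Y)^{2\ell-u}$ such choices of primes. Write $\fb=\fc\fb_1$ and $\fb'=\fc\fb_2$ with $\fb_1,\fb_2$ coprime. Then $\fb_1\overline{\fb_2}\in\A$, which forces $\fb_1\overline{\fb_2}=\overline{\mathfrak m}$. This leaves at most $4^\ell$ choices of $(\fb_1,\fb_2)$. One of these two ideals has norm at least $Y^{\ell-u}$, so there are $O(ZY^{u-\ell})$ choices of $\fc$. Summing over $u\leq\ell$ completes the count.
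\end{proof}

\begin{lemma}\label{lem:MR}
Let $w\in C_c^\infty((0,\infty))$ and put $S(\chi):=X^{-1}\sum_{\fa\in\A}f(\Nm\fa)\chi(\fa)w(\Nm\fa/X)$. Then
\[
\lim_{H\to\infty}\limsup_{X\to\infty}\sum_{|k(\chi)|\leq X/H}|S(\chi)|^2=0.
\]
\end{lemma}

\begin{proof}
For $\chi\in\Xi_q$, put $\widetilde\chi(\fa):=\chi(\fa)/\chi(\overline\fa)$. This character has frequency $2k(\chi)$.

\smallskip
\noindent\textit{Step 1: frequency zero.} There are finitely many such $\chi$, all of finite order. Suppose that the series in \ref{H3} converges for $g=(f\circ\Nm)\chi$. Comparing $\fp$ with $\overline\fp$ and using \ref{H1}, we see that $\widetilde\chi$ is trivial. By Hilbert's Theorem 90 for id\`ele classes, $\chi$ is then a Dirichlet character composed with the norm. This makes $f$ $D$-pretentious, contrary to our assumption. Hence $g$ has mean value zero. M\"obius inversion over rational divisors gives $S(\chi)=o(1)$.

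\smallskip
\noindent\textit{Step 2: a factorization.} After rescaling, we may assume that $w$ is supported in $(0,1]$ and that $w(x)=\int x^{it}\,d\nu(t)$, where $|\nu|$ is a probability measure. Put
\begin{align*}
\Pi_Y(\chi,t)&:=\frac1Y\sum_{\fp\in\A,\ Y<\Nm\fp\leq2Y}f(\Nm\fp)\chi(\fp)\Nm\fp^{it},\\
R_Y(\chi,t)&:=\frac YX\sum_{\fb\in\A,\ \Nm\fb\leq X/Y}f(\Nm\fb)\chi(\fb)(\Nm\fb/X)^{it}.
\end{align*}
Let $y,y'\in\N$, with $y'/y$ large and $2^{y'}\leq X^{1/8}$. Let $L=\log(y'/y)+O(1)$ be the sum of $1/\Nm\fp$ over $\fp\in\A$ with $2^y<\Nm\fp\leq2^{y'}$, and let $\omega(\fa)$ count those of these primes which divide $\fa$. We claim that
\[
S(\chi)=\frac1L\sum_Y\int\Pi_Y(\chi,t)R_Y(\chi,t)\,d\nu(t)+S_0(\chi),\qquad\sum_{|k(\chi)|\leq X}|S_0(\chi)|^2\ll\frac1L,
\]
where $Y$ runs over the powers of two in $[2^y,2^{y'})$.

Indeed, the Tur\'an--Kubilius inequality gives $\sum_{\Nm\fa\leq X}(\omega(\fa)-L)^2\ll XL$. By Lemma \ref{lem:sieve}, we may therefore insert the factor $\omega(\fa)/L$ and write $\fa=\fp\fb$ with $\fb\in\A$ and $\overline\fp\nmid\fb$. Dropping the last condition adds ideals $p\fc$, with $\fc\in\A$ and with coefficients $O(1/LX)$. By Lemma \ref{lem:sieve}, their mean square is
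\[
\ll\frac1{L^2X}\sum_{p,p'}\frac X{\max(p,p')^2}\ll\frac1L,
\]
which proves the claim. Consequently, every set $\mathcal T$ of characters with $|k(\chi)|\leq X$ satisfies
\begin{equation}\label{eq:factor}
\sum_{\chi\in\mathcal T}|S(\chi)|^2\ll\frac1L+(y')^2\max_Y\sum_{\chi\in\mathcal T}\Big|\int\Pi_YR_Y\,d\nu\Big|^2.
\end{equation}

\smallskip
\noindent\textit{Step 3: the iteration.} Fix a large integer $y_1$, and put
\[
y_{j+1}:=y_j^3,\qquad\eta:=c_0/6,\qquad\alpha_j:=\eta\Big(1-\frac1{2j}\Big).
\]
Let $J$ be maximal with $y_J^2\leq\sqrt{\log X}$, so that $y_J>(\log X)^{1/12}$. \textit{Level $j$} consists of the powers of two in $[2^{y_j},2^{y_j^2})$. Write $\|\cdot\|$ for the norm of $L^2(|\nu|)$, and call $\chi$ \textit{$j$-small} if $\|\Pi_Y(\chi,\cdot)\|\leq Y^{-\alpha_j}$ for all $Y$ of level $j$. Among the characters with $0<|k(\chi)|\leq X/H$, let $\mathcal T_j$ consist of those for which $j\leq J$ is the first such index, and let $\mathcal U$ consist of the rest.

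We apply \eqref{eq:factor} to $\mathcal T_j$ with $(y,y')=(y_j,y_j^2)$, so that $L\gg3^j\log y_1$. If $H\geq2^{y_1^2}$ and $Y$ has level $1$, then Lemma \ref{lem:sieve} gives $\sum_{\mathcal T_1}\|R_Y\|^2\ll1$. The last term of \eqref{eq:factor} is then $O(y_1^42^{-\eta y_1})$.

Now let $j\geq2$ and let $Y$ have level $j$. Each $\chi\in\mathcal T_j$ satisfies $\|\Pi_V\|>V^{-\alpha_{j-1}}$ for some $V$ of level $j-1$. Put $\ell:=\lceil\log Y/\log V\rceil$. By H\"older's inequality and Lemma \ref{lem:moments},
\[
\sum_{\chi\in\mathcal T_j}\|\Pi_Y\|^2\|R_Y\|^2\leq\sum_VY^{-2\alpha_j}V^{2\ell\alpha_{j-1}}(C\ell)^{2\ell}\leq Y^{-\eta/j^2}\sum_VV(C\ell)^{2\ell}.
\]
Since $V\leq Y^{1/y_{j-1}}$, $\ell\ll(\log Y)/y_{j-1}$ and $\ell\leq y_{j-1}^6$, the last sum is $Y^{O((\log y_{j-1})/y_{j-1})}$. For large $y_1$, the last term of \eqref{eq:factor} is thus $O(y_j^42^{-\eta y_j/(2j^2)})$. Altogether, the sets $\mathcal T_j$ contribute $O(1/\log y_1)$.

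\smallskip
\noindent\textit{Step 4: the remaining characters.} Apply Lemma \ref{lem:moments} at level $J$, with $Z=1$ and $\ell=\lceil\log X/\log Y\rceil$. This gives $|\mathcal U|\leq X^{3\eta}$ for large $X$. Fix a small $\delta\in(0,c_0)$ and use \eqref{eq:factor} with $2^y\asymp X^{\delta^2}$ and $2^{y'}\asymp X^\delta$, so that $L=\log(1/\delta)+O(1)$. It suffices to prove that, uniformly in $Y$ and $t$,
\begin{equation}\label{eq:top}
\sum_{\chi\in\mathcal U}|\Pi_Y(\chi,t)R_Y(\chi,t)|^2=o\big((\log X)^{-2}\big).
\end{equation}

By duality and \ref{H2},
\[
\sum_{\chi\in\mathcal U}|R_Y(\chi,t)|^2\ll1+|\mathcal U|(X/Y)^{-1/2}X^{1/2-c_0}\ll1.
\]
We may therefore restrict \eqref{eq:top} to the set $\mathcal V\subseteq\mathcal U$ on which $|\Pi_Y(\chi,t)|>(\log X)^{-2}$. By Lemma \ref{lem:moments}, we have $|\mathcal V|\leq(\log X)^{O_\delta(1)}$. Duality and \ref{H1} then give
\[
\sum_{\chi\in\mathcal V}|\Pi_Y(\chi,t)|^2\ll_\delta(\log X)^{-2}.
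\]

It remains to show that $R_Y(\chi,t)=o(1)$ uniformly for $0<|k(\chi)|\leq X$. We argue as Erd\H os and Hall \cite{EH} do. The function $\lambda(n):=\sum_{\fb\in\A,\,\Nm\fb=n}\chi(\fb)$ is multiplicative. It is bounded by $2$ at prime powers, and it vanishes at primes which are not split. At a split prime $p=\fp\overline\fp\nmid q$,
\[
|\lambda(p)|=|1+\widetilde\chi(\fp)|\leq\tfrac12\big(3+\operatorname{Re}\widetilde\chi(\fp)\big).
\]
Put $Z:=X/Y$ and fix $\eps>0$. We apply \ref{H1} to $\widetilde\chi$ on the range $X^\eps<p\leq Z$, and then use \cite[Theorem 01]{HT}. For large $X$, this yields
\[
|R_Y(\chi,t)|\leq\frac1Z\sum_{n\leq Z}|\lambda(n)|\ll\frac1{\log Z}\exp\bigg(\sum_{p\leq Z}\frac{|\lambda(p)|}p\bigg)\ll\eps^{1/4}.
\]
This proves \eqref{eq:top}. As $y_1$ and $1/\delta$ may be arbitrarily large, the lemma is proved.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sector}]
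Only vectors of length $\asymp M$ contribute. Each has $O(1)$ partners for each value of the determinant, and hence $O(H)$ partners in all. We may therefore discard a set of vectors of small density, and we may approximate $\Psi$ uniformly by functions supported in a fixed compact set.

Choose $q$ so that $\beta$ is periodic modulo $q\OO$ and $q\OO\subseteq p\Lambda$ for all $p\mid q$. Call $\xi,\xi_0\in\Lambda'$ equivalent if $\xi/\xi_0\equiv^+1\Mod q$. Finitely many classes cover $\Lambda'$, apart from vectors divisible by a high power of a prime ideal above $q$. We may thus assume that $\beta$ is the indicator function of a product $\mathcal C_1\times\mathcal C_2$ of two classes.

The vectors $\xi,\xi'$ are parallel up to an angle $O(H/M^2)$. Using a partition of unity, and replacing $\xi'$ by $-\xi'$ if necessary, we may assume that they lie in the same small cone. There, for fixed $H$, the weight is within $o(1)$ of a fixed continuous compactly supported function of
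\[
|\Nm\xi|/M^2,\qquad|\Nm\xi'|/M^2,\qquad\vartheta(\xi),\qquad(\vartheta(\xi)-\vartheta(\xi'))M^2/H.
\]
We approximate this function by linear combinations of products of four smooth functions, the last of which is a convolution. The normalized sum is then reduced to integrals $\int\varphi(\theta)S_1(\theta)\overline{S_2(\theta)}\,d\theta+o(1)$, where
\[
S_i(\theta):=\frac1H\sum_{\xi\in\mathcal C_i}F(\xi)\,w_i\Big(\frac{|\Nm\xi|}{M^2}\Big)\kappa_i\Big(\frac{(\vartheta(\xi)-\theta)M^2}H\Big)
\]
and $\varphi,w_i,\kappa_i$ are fixed, smooth and compactly supported.

For $\xi\in\mathcal C_i$ we have $(\xi)=\fd_i\fa$, where $\fd_i$ is fixed and $\fa$ runs over the ideals of $\A$ in one narrow ray class. The ideal $\fa$ determines $\xi$ up to a unit $\equiv^+1\Mod q$. Put $X:=M^2/\Nm\fd_i$. Up to a constant factor and a translation, $S_i$ is thus the restriction to one circle of $\mathcal G_q$ of a function whose Fourier coefficients are $O(|\widehat{\kappa_i}(k(\chi)H/M^2)S(\chi)|)$, with $w=w_i$. We apply Parseval's identity, and use Lemma \ref{lem:sieve} on dyadic ranges of frequencies beyond $X/\sqrt H$. This gives
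\[
\int|\varphi||S_i|^2\,d\theta\ll\sum_{|k(\chi)|\leq X/\sqrt H}|S(\chi)|^2+\frac1H.
\]
Lemma \ref{lem:MR} and the Cauchy--Schwarz inequality complete the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:lines}: Exchanging prime factors}\label{sec:exchange}

In this section, we remove the congruence described in the introduction. For $t\neq0$ and $u\in(\Z/t\Z)^\times$, put
\[
\mathcal W(t,u):=\{(\xi,\xi')\in\Lambda'\times\Lambda'\,:\,\det(\xi',\xi)=t,\ \xi'\equiv u\xi\Mod{t\Lambda}\}.
\]
These sets partition the primitive pairs of determinant $t$. Fixing an integer representative of $u$ and writing $\xi'=u\xi+tz$ identifies $\mathcal W(t,u)$ with the set of matrices $(z,\xi)\in\mathrm{SL}_2(\Z)$. Let $r=r(\xi,\xi'):=\langle\xi',\xi\rangle/|\xi|^2$, so that $\xi'=r\xi+O(|t|/|\xi|)$.

We need the classical equidistribution of $\mathrm{SL}_2(\Z)$ in congruence classes and Iwasawa coordinates. It is a consequence of the bounds for Kloosterman sums; see also \cite{Goo, GN}.

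\begin{lemma}\label{lem:equi}
Fix $t,u$, a modulus $m$, a class $g\in\mathrm{SL}_2(\Z/m\Z)$, and $\psi\in C_c((\R^2\setminus\{0\})\times\R)$. Then
\[
\lim_{M\to\infty}\frac1{M^2}\sum_{\substack{(\xi,\xi')\in\mathcal W(t,u)\\(z,\xi)\equiv g\Mod m}}\psi(\xi/M,r)=\frac1{\zeta(2)\,|t|\,|\mathrm{SL}_2(\Z/m\Z)|}\int_{\R^3}\psi.
\]
\end{lemma}

Call a Dirichlet character $\chi$ modulo $|t|$ \textit{exceptional} if, for one of the two signs of $t$ and some $\psi\in C_c(K_\R^\times\times\R)$, the sum
\begin{equation}\label{eq:corr}
\frac1{M^2}\sum_{u}\chi(u)\sum_{(\xi,\xi')\in\mathcal W(t,u)}F(\xi)\overline{F(\xi')}\psi(\xi/M,r)
\end{equation}
does not tend to zero as $M\to\infty$. The next proposition is the key step of the paper.

\begin{proposition}\label{prop:exchange}
There is $q_1\in\N$, depending only on $f$ and $Q$, which is divisible by the conductor of every exceptional character.
\end{proposition}

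The proof uses the abundance of close divisors, in the spirit of Maier and Tenenbaum \cite{MT}. Here the pigeonhole principle is enough, because there are two algebraic integers to draw primes from and $2\log2>1$.

\begin{proof}
Fix a multiple $q$ of $2D$ with $q\OO\subseteq\Lambda$. For $i=1,2$, let $\chi_i$ be exceptional, with data $t_i,\psi_i$, and put $m:=q|t_1t_2|$. We shall show that
\begin{equation}\label{eq:goal}
\chi_1(\Nm\gamma_0)=\chi_2(\Nm\gamma_0)\qquad\text{for all }\gamma_0\equiv^+1\Mod q\text{ coprime to }m.
\end{equation}
The norm is surjective on local units at $p\nmid q$, and it is an open map at $p\mid q$. So \eqref{eq:goal} implies that the conductor of $\chi_1\overline{\chi_2}$ divides an integer depending only on $K$ and $q$. Fixing $\chi_1$ then gives the proposition.

\smallskip
\noindent\textit{Step 1: states.} Let $p\nmid m$ be a split prime, and let $(\xi,\xi')$ be a pair of determinant $t_i$. Then $p\nmid\xi\overline{\xi'}$, so at most one prime $\fp$ above $p$ divides $\xi\overline{\xi'}$. Define the \textit{state} of the pair at $p$ to be
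\[
\begin{cases}
(\fp,+)&\text{if }v_\fp(\xi)=1\text{ and }v_\fp(\overline{\xi'})=0,\\
(\fp,-)&\text{if }v_\fp(\xi)=0\text{ and }v_\fp(\overline{\xi'})=1,\\
0&\text{if neither case occurs for any }\fp\mid p.
\end{cases}
\]
By Lemma \ref{lem:equi}, the states at any finite set of primes become independent of each other, and of $(\xi/M,r)$, as $M\to\infty$. A count in $\OO\otimes\Z_p\cong\Z_p^2$ shows that each of the four non-zero states has probability
\[
a_p=\frac{(1-1/p)^2}{p+1},
\]
whatever $t_i$ and $u$ may be. Write $\mathbb P$ for the resulting product measure.

For each $i$, choose a sequence of $M$ along which \eqref{eq:corr} tends to some $c_i\neq0$. By a diagonal argument, we may assume that the sum also converges when restricted to any state vector $\omega$ on any finite set $\mathcal P$ of primes. Write this limit as $\mathbb P(\omega)c_i(\omega)$. By Lemma \ref{lem:equi}, the numbers $c_i(\omega)$ are uniformly bounded. They form a martingale as $\mathcal P$ increases, so they are the conditional expectations of a single bounded function of mean $c_i$. Approximating that function by one which depends on finitely many primes, we obtain
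\begin{equation}\label{eq:tail}
\E\,|c_i(\omega)-c_i|\longrightarrow0\qquad\text{as }\min\mathcal P\to\infty.
\end{equation}

\smallskip
\noindent\textit{Step 2: the symmetry.} Let $\omega'$ arise from $\omega$ by changing some signs, so that $\mathbb P(\omega')=\mathbb P(\omega)$. Put
\[
\fg:=\prod_{(\fp,+)\in\omega'}\fp\ \Big/\prod_{(\fp,+)\in\omega}\fp.
\]
Let $\eps>0$ be small, and suppose that
\begin{equation}\label{eq:gamma}
\fg=(\gamma),\qquad\gamma/\gamma_0\equiv^+1\Mod m,\qquad|\log\Nm\gamma|+|\vartheta(\gamma)|\leq\eps.
\end{equation}
Consider the map
\[
(\xi,\xi')\longmapsto(\gamma\xi,\ \xi'/\overline\gamma)=(\gamma\xi,\ \gamma\xi'/\Nm\gamma).
\]
It preserves $\xi\overline{\xi'}$, and hence the determinant. At a prime whose sign is changed, it moves $\fp$ from one of $\xi,\overline{\xi'}$ to the other. At every other prime $p$, both $\gamma$ and $\overline\gamma$ act as automorphisms of $\Lambda\otimes\Z_p$. The map is therefore a bijection from the primitive pairs of determinant $t_i$ in state $\omega$ to those in state $\omega'$.

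It replaces $u$ by $u/\Nm\gamma$ and $r$ by $r/\Nm\gamma+o(1)$, and it multiplies $F(\xi)\overline{F(\xi')}$ by $f(\Nm\gamma)^2$. The element $\gamma$ is within $O(\eps)$ of $1$ in $K_\R$. By Lemma \ref{lem:equi} and the uniform continuity of $\psi_i$, we obtain
\begin{equation}\label{eq:move}
c_i(\omega')=f(\Nm\gamma)^2\,\overline{\chi_i}(\Nm\gamma_0)\,c_i(\omega)+o_{\eps\to0}(1),
\end{equation}
uniformly in $\mathcal P$ and $\omega$. Suppose that, for each $\eps$, we can arrange \eqref{eq:gamma} with $c_i(\omega)$ and $c_i(\omega')$ within $\eps$ of $c_i$ for $i=1,2$. Since $c_i\neq0$, equation \eqref{eq:move} then shows that both $\chi_1(\Nm\gamma_0)$ and $\chi_2(\Nm\gamma_0)$ equal $f(\Nm\gamma)^2+o_{\eps\to0}(1)$. This gives \eqref{eq:goal}.

\smallskip
\noindent\textit{Step 3: finding $\gamma$.} Let $Y\to\infty$ and put $\delta:=(\log Y)^{-2}$. The \textit{bin} $j$ consists of the split primes with $(j-1)\delta<\log p\leq j\delta$. Let $\mathcal P$ be the union of the bins with $Y^{1/10}<j\delta\leq Y$, and choose $\omega$ at random. The number $n$ of primes in a non-zero state has mean
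\[
\sum_{p\in\mathcal P}4a_p=\tfrac95\log Y+O(1),
\]
and its variance is no larger. Two of these primes share a bin with probability $O(\sum_jj^{-2})=o(1)$. Hence, with probability $1-o(1)$, they occupy distinct bins $j_1<\cdots<j_n$, and
\[
1.7\log Y\leq n\leq2\log Y.
\]

Condition on such a list of bins. The corresponding prime ideals $\fp_1,\ldots,\fp_n$ and the $n$ signs are then independent. The signs are uniform. The ideal $\fp_l$ is chosen with weight $a_p/(1-4a_p)$, and so it is uniformly distributed over the prime ideals above bin $j_l$, up to a factor $1+o(1)$.

The sum $\pm j_1\pm\cdots\pm j_n$ takes $O(Y(\log Y)^3)$ values, while there are $2^n\geq Y^{1.1}$ sign vectors. Pairing vectors with the same sum, we obtain an involution of $\{\pm\}^n$ which preserves the sum and has $o(2^n)$ fixed points. We choose it in terms of the list of bins alone. This defines a measure-preserving involution $\omega\mapsto\omega'$, which we take to be the identity on the states discarded above.

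Now condition also on a sign vector which is not fixed. Then
\[
\fg=\prod_{l=1}^n\fp_l^{e_l},\qquad\sum_{l=1}^ne_lj_l=0,
\]
with fixed $e_l\in\{0,\pm1\}$, not all zero. Thus $|\log\Nm\fg|\leq n\delta=o(1)$. For each fixed non-trivial $\chi\in\Xi_m$, the prime ideal theorem and \ref{H1} give $\E\chi(\fp_l)=o(1)$. By independence, $\E\chi(\fg)=o(1)$. Hence $[\fg]$ becomes equidistributed in $\mathcal G_m$, by Weyl's criterion.

The conditions on the ray class and on the angle in \eqref{eq:gamma} hold when $[\fg]$ lies in a certain non-empty open arc. So \eqref{eq:gamma} holds with a probability which is bounded away from zero as $Y\to\infty$. By \eqref{eq:tail}, the four numbers $c_i(\omega),c_i(\omega')$ are within $\eps$ of $c_i$ with probability $1-o(1)$. For large $Y$, both events occur together, as required in Step 2.
\end{proof}

We now combine the two propositions.

\begin{proof}[Proof of Theorem \ref{thm:lines}]
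Put $M:=H\sqrt X$. We claim that it suffices to prove, for each $Q$ and each $\Phi\in C_c(K_\R^\times\times K_\R^\times)$, that
\[
V:=\frac1{M^2}\sum_{z\in\Lambda'}\bigg|\sum_{\xi\,:\,\det(z,\xi)=1}F(\xi)\,\Phi\Big(\frac{Hz}M,\frac\xi M\Big)\bigg|^2
\]
tends to zero as $M\to\infty$ and then $H\to\infty$.

Indeed, each $G\in\mathcal Q_D(X)$ can be written as $G(s)=Q(sz+w)$ with $\det(z,w)=1$, where $Q$ belongs to a finite set of class representatives. After applying an automorph of $Q$, we may assume that $|z|\asymp\sqrt A$. Then $w=(B/2A)z+O(1/|z|)$. The pair $(Q,z)$ determines $G$. In particular, only $O(\eps X)$ polynomials have $A\leq\eps X$. For the others, $Hz/M$ lies in a compact set $\mathcal K\subset K_\R^\times$. Choose $\Phi$ so that, near $\{(a,\rho a):a\in\mathcal K,\ \rho\in\R\}$, it is a continuous function of $\rho$ lying between $1_{[2\eps,1]}$ and $1_{[\eps,1+\eps]}$. The inner sum then differs from $\sum_{s\leq H}f(|G(s)|)$ by $O(\eps H+1)$, which proves the claim.

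Expand the square in $V$, writing the second vector as $\xi'=\xi+tz$. Only values $|t|\ll H$ occur, and each contributes $O(1/H)$. For $t\neq0$, the pair $(\xi,\xi')$ runs over $\mathcal W(t,1)$. Given a new $\eps>0$, let $\varphi:\R\to[0,1]$ be continuous, equal to $0$ near $0$, and equal to $1$ outside $[-\eps,\eps]$. Put
\[
\Psi(a,b,\tau):=\varphi(\tau)\,\Phi\Big(\frac{b-a}\tau,a\Big)\overline{\Phi\Big(\frac{b-a}\tau,b\Big)}.
\]
This function is continuous and compactly supported, and
\[
V=\frac1{M^2}\sum_{t\neq0}\ \sum_{(\xi,\xi')\in\mathcal W(t,1)}F(\xi)\overline{F(\xi')}\,\Psi\Big(\frac\xi M,\frac{\xi'}M,\frac tH\Big)+O\Big(\eps+\frac1H\Big).
\]

For fixed $H$ there are finitely many $t$, and $\xi'/M=r\xi/M+o(1)$. Detect the condition $u=1$ by characters modulo $|t|$. By Proposition \ref{prop:exchange}, those whose conductor does not divide $q_1$ contribute $o(1)$. Summing over the others, we obtain
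\[
V=\frac1{HM^2}\sum_{\xi,\xi'\in\Lambda'}F(\xi)\overline{F(\xi')}\beta(\xi,\xi')\,\frac{\Psi(\xi/M,\xi'/M,t/H)}{|t/H|}+O\Big(\eps+\frac1H\Big)+o(1),
\]
where $t=\det(\xi',\xi)\neq0$ and
\[
\beta(\xi,\xi'):=\frac{|t|}{\phi(|t|)}\,\phi\big((t,q_1)\big)\,1_{\xi'\equiv\xi\Mod{(t,q_1)\Lambda}}.
\]

Finally, truncate the product $|t|/\phi(|t|)=\prod_{p\mid t}(1-1/p)^{-1}$ to the primes $p\leq y$. The mean error over $0<|t|\ll H$ tends to zero as $y\to\infty$, uniformly in $H$, and each $t$ accounts for $O(M^2)$ pairs. The truncated weight is periodic and independent of $H$. Proposition \ref{prop:sector} now gives $\limsup_H\limsup_MV\ll\eps$, and the proof is complete.
\end{proof}

\section{Proof of Theorem \ref{thm:main}: $\textnormal{(iii)}\implies\textnormal{(i)}$}\label{sec:suff}

We prove the stronger Theorem \ref{thm:count}. Theorem \ref{thm:lines} handles the non-pretentious functions. For the others, we adapt the concentration estimates and the $Q$-trick of \cite{FKM} to a weight supported on the middle divisors of $P(n)$.

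Write $P(x)=ax^2+bx+c$ and $D=b^2-4ac$, and assume (iii). Let $\mathcal P_0$ be the set of primes $p$ for which $P$ has a root in $\Z_p$. Such a root is simple, so $P(\Z_p)\supseteq p^{e_p}\Z_p$ for some $e_p\geq0$. For an integer $y\geq|2aD|$, put
\[
\Phi_y:=\bigg\{\prod_{p\in\mathcal P_0,\ p\leq y}p^{v_p}\,:\,e_p\leq v_p<e_p+y\bigg\},\qquad W:=y!\prod_{m\in\Phi_y}m,\qquad W_1:=2aW.
\]
For each $m\in\Phi_y$, condition (iii) and the Chinese remainder theorem provide $n_m\in\Z$ such that, for all $p\leq y$,
\begin{equation}\label{eq:local}
P(n_m)\equiv\begin{cases}m&\text{if }p\in\mathcal P_0,\\1&\text{if }p\notin\mathcal P_0\end{cases}\qquad\Mod{p^{v_p(W)}}.
\end{equation}

Let $Q_m(x_1,x_2):=ax_1^2+P'(n_m)x_1x_2+P(n_m)x_2^2$, a form of discriminant $D$. Fix a closed cone around $(1,0)$, with its vertex removed, on which $Q_m>0$ and which is disjoint from its images under the non-trivial proper automorphs of $Q_m$. For $H\in\N$, let $\mathcal S_m(X,H)$ be the set of matrices $(z,w)\in\mathrm{SL}_2(\Z)$ which are congruent to the identity modulo $W_1$, have $z$ in this cone, and satisfy
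\[
Q_m(sz+w)=As^2+Bs+C,\qquad X/2<A\leq X,\qquad HW_1\leq\frac B{2A}<2HW_1.
\]
To such a matrix we attach the integers $d:=A/a$ and $n:=(B-b)/2a$. They determine the matrix, and
\begin{equation}\label{eq:split}
P(n)=dC,\qquad d\equiv1\Mod W,\qquad n\equiv n_m\Mod W.
\end{equation}
By \eqref{eq:local} and Hensel's lemma, every prime factor of $P(n)$ lies in $\mathcal P_0$. Moreover, $P(n)/m$ is a product of split primes exceeding $y$.

Apply Lemma \ref{lem:equi} with $t=-1$ and $(\xi,\xi')=(z,w)$, noting that $B/2A=r+o(1)$. It shows that $|\mathcal S_m(X,H)|\sim\kappa_mXH$ as $X\to\infty$, with $\kappa_m>0$ independent of $H$. It also shows that $(A/X,B/2A)$ becomes uniformly distributed in its rectangle. In particular,
\begin{equation}\label{eq:arch}
\text{the limiting distribution of }P(n)/X^2\text{ on }\mathcal S_m(X,H)\text{ does not depend on }m.
\end{equation}

Given $X_0\in\N$, choose $m\in\Phi_y$ uniformly, choose $X\in[X_0/H,X_0]$ with $\log X$ uniform, and then choose an element of $\mathcal S_m(X,H)$ uniformly. Write $\E$ for the resulting expectation. Let $\mathcal D$ be the set of $f\in\mathcal M$ which agree on $\mathcal P_0$ with a Dirichlet character whose modulus has no prime factor in $\mathcal P_0$. This is a Borel set containing the constant function $1$.

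\begin{proposition}\label{prop:limit}
For every $f\in\mathcal M$,
\[
\lim_{y\to\infty}\limsup_{H\to\infty}\limsup_{X_0\to\infty}\big|\E f(P(n))-1_{\mathcal D}(f)\big|=0.
\]
\end{proposition}

\begin{proof}
Suppose first that $f$ is not $D$-pretentious, so that $f\notin\mathcal D$. The elements of $\mathcal S_m(X,H)$ with a given $z$ have $w=w_0+W_1sz$ with $H\leq s<2H$, where
\[
Q_m(w_0+W_1sz)\in\mathcal Q_{DW_1^2}(W_1^2X)
\]
as a polynomial in $s$. Distinct $z$ give distinct polynomials. By \eqref{eq:split}, we have $f(P(n))=f(d)f(Q_m(w))$, and $d$ depends only on $z$. The assertion follows from Theorem \ref{thm:lines} and the Cauchy--Schwarz inequality.

Suppose now that \eqref{eq:pret} holds, and let $y$ be so large that the modulus of $\chi$ divides $y!$. For split $p>y$, write $f(p)=\chi(p)p^{i\tau}e^{i\theta_p}$ with $|\theta_p|\leq\pi$. With all sums taken over split primes, put
\[
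g(k):=\sum_{p>y}\theta_pv_p(k),\qquad\rho(X):=2\sum_{y<p\leq X}\frac{\theta_p}p,\qquad\eps(y):=\frac1y+\sum_{p>y}\frac{\theta_p^2}p.
\]
By \eqref{eq:pret}, we have $\eps(y)\to0$. We claim that
\begin{equation}\label{eq:conc}
\limsup_{X\to\infty}\frac1{|\mathcal S_m(X,H)|}\sum_{\mathcal S_m(X,H)}\big(|g(d)-\rho(X)|^2+|g(C)-\rho(X)|^2\big)\ll\eps(y),
\end{equation}
with an absolute implied constant.

To see this, split $g$ and $\rho$ at some $y'>y$. By Lemma \ref{lem:equi}, the valuations $v_p(d)$ for $y<p\leq y'$ become independent. Each is positive with probability $2/(p+1)$, and is at least $j$ with probability $O(p^{-j})$. The same holds for $v_p(C)$. So these primes contribute $O(\eps(y))$.

For $p>y'$, regard $z$ and $w$ as elements of $\OO$. They have norm $O_{m,y,H}(X)$, and each ideal arises as $(z)$ or as $(w)$ from $O_{m,y,H}(1)$ matrices. The Tur\'an--Kubilius inequality for ideals therefore bounds the contribution of these primes by $O_{m,y,H}(\eps(y'))+o(1)$. The same comparison with ideals disposes of high powers of the primes $p\leq y'$. Letting $y'\to\infty$ proves \eqref{eq:conc}.

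Factor $\chi=\chi_0\chi_*$, where the modulus of $\chi_0$ has all its prime factors in $\mathcal P_0$ and that of $\chi_*$ has none. By \eqref{eq:local}, we have $\chi(P(n)/m)=\overline{\chi_*}(m)$. Hence
\[
f(P(n))=f_*(m)P(n)^{i\tau}e^{i(g(d)+g(C))},\qquad f_*(m):=f(m)\overline{\chi_*}(m)m^{-i\tau}.
\]
By \eqref{eq:arch} and \eqref{eq:conc}, it follows that
\[
\limsup_{X_0\to\infty}|\E f(P(n))|\leq\frac1{|\Phi_y|}\bigg|\sum_{m\in\Phi_y}f_*(m)\bigg|+O\big(\sqrt{\eps(y)}\big).
\]

If $f_*(p)\neq1$ for some $p\in\mathcal P_0$, then summing a geometric series shows that the right-hand side tends to zero with $y$. Otherwise, $f(p)=\chi_*(p)p^{i\tau}$ on $\mathcal P_0$, and \eqref{eq:local} gives $f(P(n))=P(n)^{i\tau}$ exactly. If $\tau\neq0$, then \eqref{eq:arch} and the average over $\log X$ give
\[
\E P(n)^{i\tau}\ll\frac1{|\tau|\log H}+o(1).
\]
If $\tau=0$, then $f\in\mathcal D$. This proves the proposition for all $f\notin\mathcal D$. For $f\in\mathcal D$ and large $y$, condition \eqref{eq:local} gives $f(P(n))=1$ identically.
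\end{proof}

To remove the weight, we use the Erd\H os--Hooley function
\[
\Delta(k):=\max_{u\in\R}|\{d\mid k\,:\,e^u<d\leq e^{u+1}\}|.
\]
The following argument is due to Tenenbaum \cite{Ten}.

\begin{lemma}\label{lem:delta}
Let $\mathcal N\subseteq\N$, and suppose that $\sum_{n\leq x,\,n\in\mathcal N}\Delta(|P(n)|)\gg x$ for all large $x$. Then
\[
|\mathcal N\cap[1,x]|\geq\frac x{(\log x)^{\log4-1+o(1)}}.
\]
\end{lemma}

\begin{proof}
It is proved in \cite{Ten} that, for irreducible $P$ and fixed $t>1$,
\[
\sum_{n\leq x}\Delta(|P(n)|)^t\leq x(\log x)^{2^t-t-1+o(1)}.
\]
H\"older's inequality gives the conclusion with exponent $(2^t-t-1)/(t-1)$, and this tends to $\log4-1$ as $t\to1$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:count} and \ref{thm:main}]
We may assume that $\eps<\mu(E)^2$. By the Bochner--Herglotz theorem (see \cite[Section 2.1]{FKM}), there is a finite positive measure $\sigma$ on $\mathcal M$ such that
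\[
\mu(E\cap T_k^{-1}E)=\int_{\mathcal M}f(k)\,d\sigma(f)\quad(k\in\N),\qquad\sigma(\{1\})\geq\mu(E)^2.
\]
Apply Fatou's lemma to the three limits in Proposition \ref{prop:limit}. We may then fix $y$ and $H$ such that, for all large $X_0$,
\[
\E\,\mu(E\cap T_{P(n)}^{-1}E)\geq\sigma(\mathcal D)-\eps/2\geq\mu(E)^2-\eps/2.
\]

Let $\mathcal N$ be the set counted in Theorem \ref{thm:count}. The last inequality shows that $n\in\mathcal N$ with probability at least $\eps/2$. Hence, for some $m$ and $X$, there are $\gg X_0$ elements of $\mathcal S_m(X,H)$ with $n\in\mathcal N$. They give distinct pairs $(n,d)$ with $d\mid P(n)$ and $d\asymp n\asymp X_0$. Lemma \ref{lem:delta} now proves Theorem \ref{thm:count}.

In particular, (iii) implies (i). Since (i) implies (ii), Section \ref{sec:nec} completes the proof of Theorem \ref{thm:main}.
\end{proof}

\section{Proofs of Corollaries \ref{cor:dio} and \ref{cor:omega}}

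\begin{proof}[Proof of Corollary \ref{cor:dio}]
If (iii) holds, apply Theorem \ref{thm:count} to the rotations of $(\mathbb S^1)^r$ by $(f_1(n),\ldots,f_r(n))$ and to a small neighborhood of the identity. If (iii) fails, let $f_1,\ldots,f_r$ be the compositions of the homomorphism $c$ of Section \ref{sec:nec} with all the characters of its finite target. Then $\max_j|f_j(P(n))-1|$ is bounded away from zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:omega}]
There are $\gg X$ pairs $(d,\nu)$ with $d\leq X$, $d\mid P(\nu)$ and $0\leq2a\nu+b<2ad$. Indeed, with $q=|2aD|$, those with $(d,q)=1$ correspond to the ideals of $\A$ of norm at most $X$. These pairs give distinct polynomials $P(\nu+sd)/d\in\mathcal Q_D(aX)$.

For $k\nmid j$, the function $e^{2\pi ij\Omega(n)/k}$ is not $D$-pretentious. This is because it is a constant different from $1$ on the primes, whereas the logarithmic mean of $\chi(p)p^{i\tau}$ over the split primes is $0$ or $1$.

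Fix a large $H$. By Theorem \ref{thm:lines} and orthogonality, for all large $X$, each residue class modulo $k$ contains $\Omega(|P(\nu+sd)|)$ for $\gg XH$ of the triples $(d,\nu,s)$ with $s\leq H$. Apart from finitely many of these triples, we have $\nu+sd\asymp_Hd$. Lemma \ref{lem:delta} completes the proof.
\end{proof}

\end{document}
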